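\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\title[Lower bounds for the order of jet differentials]{Lower bounds for the order of jet differentials\\ on varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Jet differentials, varieties of general type, vanishing theorems, flex lines, jet schemes, Green--Griffiths--Lang conjecture}

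\begin{document}

\begin{abstract}
Every smooth projective variety of general type carries nonzero jet differentials of some order. We show that this order can be far larger than the dimension $n$: there are $n$-folds of general type with no jet differential of order less than $2^{2^{\lfloor n/2\rfloor-1}}$.

For hypersurfaces of $\PP^{n+1}$ the least possible order is $n$. We prove that it does not occur on a general hypersurface of degree $n+3\le d\le(n+2)(3n+1)/6$, nor on a general quintic surface, and that the least degree in which it occurs on some smooth hypersurface of general type is $n^{2+o(1)}$. On a general hypersurface of degree $n+3$ the order is at least $(1-o(1))\,n\log n$.
\end{abstract}

\maketitle

\section{Genesis}

In 1979 Green and Griffiths found that every surface of general type carries jet differentials, provided one is willing to differentiate often enough \cite{GG80}. It took thirty years to remove the word ``surface''. Merker did so for hypersurfaces \cite{Mer10}, and Demailly for all varieties of general type \cite{Dem11}. In each of these theorems the order of differentiation is taken to be very large.

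Meanwhile a second theory had grown up, in which the order is as small as possible. Diverio showed that a smooth hypersurface of dimension $n$ has no jet differentials of order less than $n$, and that it has some of order $n$ once its degree is large \cite{Div08,Div09}. Order $n$ became the standard tool for the Green--Griffiths--Lang conjecture on generic hypersurfaces. The degree required came down from $2^{n^5}$ \cite{DMR10} to a quartic polynomial in $n$ \cite{BK24}, still a long way from $n+3$.

The two theories leave one point undecided. The large order in the first, and the large degree in the second, might be due to the proofs, or they might be forced by the varieties. This note shows that they are forced.

\section{Statement, conventions, and the question}\label{sec:statement}

We first set up the notation and formulate the question. We then recall what was known, state the results, and indicate which ingredients come from earlier work.

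\subsection{Conventions}
The ground field is $\CC$, and varieties are irreducible. For a scheme $U$ we write $J_kU$ for the scheme of morphisms $\Spec\CC[t]/(t^{k+1})\to U$. If $U$ is a smooth variety of dimension $n$, then $J_kU\to U$ is a locally trivial fibration with fibre $\CC^{nk}$. A \emph{jet differential of order $k$ and weight $m\ge1$} on $U$ is a regular function $Q$ on $J_kU$ such that
\[
Q\big(f(\beta t)\big)=\beta^m\,Q\big(f(t)\big)\qquad(\beta\in\CC^*),
\]
that is, a global section of the Green--Griffiths bundle $E^{GG}_{k,m}T^*_U$. A jet differential of order $k$ is also one of order $k+1$. For $X$ smooth and projective we put
\[
k_0(X):=\min\big\{k\ge1:\ H^0(X,E^{GG}_{k,m}T^*_X)\ne0\text{ for some }m\ge1\big\}.
\]
We impose no vanishing on an ample divisor and no invariance under reparametrisation. A lower bound for $k_0(X)$ therefore applies also to jet differentials with either of these properties. A \emph{general} hypersurface is one in a nonempty Zariski open subset of the parameter space.

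\subsection{The question}
By Demailly's theorem \cite[Thm.~0.5]{Dem11}, $k_0(X)$ is finite when $X$ is of general type; see \cite{Cad26} for an algebraic proof. The results recalled in the Genesis leave the following problem open.

\begin{question}\label{q:order}
\textup{(a)} Does every $n$-fold of general type satisfy $k_0\le n$? If not, is $k_0$ at most polynomial, or at most exponential, in $n$?

\textup{(b)} Do jet differentials of order $n$ exist on hypersurfaces of $\PP^{n+1}$ of degree $n+3$, or at least of degree linear in $n$? If not, does order $O(n)$ suffice in degree $n+3$?
\end{question}

We answer each part in the negative.

\subsection{Perspective: the known bounds}
On a smooth complete intersection of dimension $n$ and codimension $c$ one has $k_0\ge n/c$ \cite{Div08}. The proof applies the vanishing theorem of Br\"uckmann and Rackwitz \cite{BR90} to the graded pieces of the jet bundle; related results are in \cite{Bro11}. This method cannot pass order $n$ on a variety of general type, because from that order on the graded pieces include the powers of $K_X$.

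In the other direction, $k_0=n$ on every smooth hypersurface of degree $d>27n^4$ \cite{Cad24}, and on every smooth surface in $\PP^3$ of degree $d\ge15$ \cite{Dem97}. Merker observed that the Morse inequality computations of \cite{DMR10} offer no hope of reaching $d=n+3$ \cite{Mer14}, but this does not decide whether the sections exist. Vanishing theorems at order $2$ on surfaces in $\PP^3$ have been proved for finitely many weights and suitable twists \cite{DEG00,HHMX26}. We know of no earlier $n$-fold of general type for which $k_0>n$ had been established.

Guo, Hou and Xie have recently proved that, in large dimension, almost every hypersurface of the optimal linear degree is hyperbolic \cite{GHX26}. Their proof does not use jet differentials. Theorem~\ref{thm:flex} below shows that jet differentials of order $n$ are not available in those degrees.

\subsection{Main results}
Let $s_0=2$, $s_{j+1}=s_j(s_j-1)+1$ be Sylvester's sequence $2,3,7,43,1807,\dots$

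\begin{theorem}\label{thm:main}
Let $n\ge2$ and $r=\lfloor n/2\rfloor$. There is a smooth projective $n$-fold $Y$ of general type with
\[
k_0(Y)\ \ge\ 2s_r-4\ \ge\ 2^{2^{r-1}} .
\]
\end{theorem}

In dimensions $4$, $6$, $8$, $10$ the bound is $10$, $82$, $3610$, $6526882$. In the lowest dimensions double covers of $\PP^n$ do better: they have $k_0\ge2n-1$ (Corollary~\ref{cor:double}). Thus order $n$ fails in every dimension $n\ge2$.

\begin{theorem}\label{thm:flex}
Let $n\ge2$ and let $X\subset\PP^{n+1}$ be a general hypersurface of degree $d\ge n+3$. If
\[
d\le\frac{(n+2)(3n+1)}{6},\qquad\text{or}\qquad(n,d)=(2,5),
\]
then $k_0(X)>n$.
\end{theorem}

\begin{theorem}\label{thm:smooth}
Let $n\ge2$ and let $X\subset\PP^{n+1}$ be any smooth hypersurface of degree $d\ge n+3$ with $k_0(X)\le n$. Then
\[
\prod_{j=2}^n\frac{d-j}{d-1}\ \ge\ \frac2{n+1},\qquad\text{and in particular}\qquad d>1+\frac{n(n-1)}{2\log\frac{n+1}2}.
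\]
For $n\ge3$, no smooth hypersurface of degree $n+3$ has a nonzero jet differential of order $n$.
\end{theorem}

The Fermat hypersurface of degree $n(n+2)$ does have such a jet differential (Remark~\ref{rem:fermat}). So the least degree of a smooth hypersurface of general type with $k_0=n$ is $n^{2+o(1)}$.

\begin{theorem}\label{thm:boxes}
Fix $C>1$ and $0<\eta<1$. If $n$ is large enough and $n+3\le d\le Cn$, then a general hypersurface $X\subset\PP^{n+1}$ of degree $d$ satisfies
\[
k_0(X)>(1-\eta)\,d\log\frac d{d-n}.
\]
In particular $k_0(X)\ge(1-o(1))\,n\log n$ for $d=n+3$.
\end{theorem}

\subsection{Organisation}
Section~\ref{sec:cone} contains three elementary lemmas. Section~\ref{sec:double} proves Theorem~\ref{thm:main} by an extension argument on the jet scheme of an affine cone. Section~\ref{sec:flex} introduces the symbol of a jet differential along the flex lines and proves Theorem~\ref{thm:flex}. Sections~\ref{sec:smooth} and~\ref{sec:beyond} prove Theorems~\ref{thm:smooth} and~\ref{thm:boxes}. Section~\ref{sec:remarks} discusses sharpness and what remains open. Sections~\ref{sec:double}--\ref{sec:beyond} are independent of one another.

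\subsection{What is new and what is not}
Several tools are borrowed. The technique of passing to an extremal term of a jet differential, read as a principal symbol, and proving that the bundle containing it has no sections, is Diverio's \cite{Div26}. There the filtration is by the degree in the highest derivative, and the conclusion is non-ampleness.

Dimension counts on jet schemes of complete intersections go back to Musta\c{t}\u{a} \cite{Mus01}. Weighted hypersurfaces built from Sylvester's sequence were used by Esser, Totaro and Wang to obtain doubly exponential behaviour of volumes and plurigenera \cite{ETW23}, and our examples are of the same kind. Lemma~\ref{lem:polar} is a case of \cite[Thm.~2.8]{PRST22}. The components and multiplicities of the jet schemes of a normal crossing divisor, which appear in Lemma~\ref{lem:count}, were computed in \cite{GS06,Yue07}. We prove the statements we need from these papers.

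To our knowledge the four theorems are new, as are the criteria behind them (Propositions~\ref{prop:hartogs}, \ref{prop:flex} and~\ref{prop:boundary}). They have in common that they work with jets on the affine cone, and not with the graded jet bundle. This is what allows them to pass order $n$.

\section{Jet differentials on the cone}\label{sec:cone}

This section records how jet differentials behave under rational maps, under reparametrisation, and near the vertex of a cone.

\begin{lemma}\label{lem:pullback}
Let $g\colon U\dashrightarrow Y$ be a dominant rational map from a smooth variety to a smooth projective variety. Then a nonzero jet differential on $Y$ pulls back to a nonzero jet differential on $U$ of the same order and weight.
\end{lemma}

\begin{proof}
The map $g$ is defined outside a closed subset of codimension at least $2$. Hence the pull-back is regular outside a subset of codimension at least $2$ of the smooth variety $J_kU$, and it extends. It is nonzero because $g$ is generically smooth, so that the induced map on jets is dominant.
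\end{proof}

In local coordinates a jet is $f(t)=\xi_0+\xi_1t+\dots+\xi_kt^k$, and a jet differential is a polynomial in the components of $\xi_1,\dots,\xi_k$ whose coefficients are functions of $\xi_0$. The \emph{degree} of a monomial is its ordinary degree in $\xi_1,\dots,\xi_k$. We call a jet differential \emph{normalised} if it is invariant under the reparametrisations $t\mapsto t/(1+\gamma t)$, $\gamma\in\CC$.

\begin{lemma}\label{lem:normalised}
If a smooth variety has a nonzero jet differential of order $k$, then it has a nonzero normalised one. In any local coordinates, every monomial of a normalised jet differential of order $k$ and weight $m$ has degree at least $2m/(k+1)$.
\end{lemma}

\begin{proof}
The one-parameter group in question is generated by a global vector field $\theta$ on the jet space, given in coordinates by $\theta\xi_j=-(j-1)\xi_{j-1}$ for $j\ge1$ and $\theta\xi_0=0$. It lowers the weight by one, preserves the degree, and kills the elements of weight $1$. So if $Q\ne0$, the last nonzero term of $Q,\theta Q,\theta^2Q,\dots$ has positive weight and is normalised.

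For each coordinate, $\theta$ acts on the span of the corresponding components of $\xi_1,\dots,\xi_k$ as the raising operator of the irreducible $\mathfrak{sl}_2$-module of dimension $k$, in which $\xi_j$ has eigenvalue $k+1-2j$. The part of degree $\ell$ of a normalised jet differential is killed by $\theta$ and has eigenvalue $(k+1)\ell-2m$. If it is nonzero, it is a highest weight vector, and this number is nonnegative.
\end{proof}

Now let $V=\CC^{n+2}$ and let $X=\{P=0\}\subset\PP(V)$ be a smooth hypersurface of degree $d$, where $\PP(V)$ is the space of lines in $V$. For $f(t)=f_0+f_1t+\dots+f_kt^k$ with $f_j\in V$, write $P(f(t))=\sum_jP_j(f)\,t^j$, and set
\[
M_k:=\{f\in V^{k+1}:\ f_0\ne0,\ P_0(f)=\dots=P_k(f)=0\}.
\]
This is the jet scheme of the punctured cone over $X$. It is smooth and irreducible of dimension $(k+1)(n+1)$, and it maps onto $J_kX$. We regard a jet differential $Q$ of order $k$ and weight $m$ on $X$ as a regular function on $M_k$. It satisfies
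\begin{equation}\label{eq:homog}
Q\big(u(t)f(\beta t)\big)=\beta^m\,Q\big(f(t)\big)
\end{equation}
for every unit $u$ of $\CC[t]/(t^{k+1})$.

\begin{lemma}\label{lem:pole}
Let $K\supset\CC$ be a field with a discrete valuation $v$ which is trivial on $\CC$. Let $f$ be a $K$-point of $M_k$ whose coordinates all have valuation $\ge0$, and let $e$ be the least valuation of a coordinate of $f_0$. Then $v(Q(f))\ge-me$.
\end{lemma}

\begin{proof}
Choose a coordinate $x_\alpha$ of $V$ with $v(x_\alpha(f_0))=e$. The power series whose $j$-th coefficient has valuation $\ge-je$ for all $j$ form a ring. It contains the inverse of each of its elements with constant term $1$, and it contains all the series $x_\beta(f(t))/x_\alpha(f_0)$. Hence it contains the series $x_\beta(f(t))/x_\alpha(f(t))$. On the affine chart $x_\alpha\ne0$ of $X$, the function $Q$ is a polynomial of weight $m$ in the coefficients of these last series.
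\end{proof}

\section{Doubly exponential order}\label{sec:double}

A jet differential is a homogeneous function of degree zero on the jets of the punctured cone. If the jets centred at the vertex have codimension two, this function extends and must be constant. We make this precise, and then construct cones for which it remains true up to a very large order.

\subsection{An extension criterion}
Let $N\ge3$ and let $P$ be a polynomial on $\CC^N$, weighted homogeneous for positive integer weights. Assume that $Z=\{P=0\}$ has an isolated singularity at the origin. Put $Z^\circ=Z\smallsetminus\{0\}$, and let $Y$ be a smooth projective model of $Z^\circ/\CC^*$. Denote by $B_k\subset J_kZ\subset\CC^{N(k+1)}$ the set of jets of $Z$ centred at the origin.

\begin{proposition}\label{prop:hartogs}
If $B_k$ has codimension at least $k+3$ in $\CC^{N(k+1)}$, then $k_0(Y)>k$.
\end{proposition}

\begin{proof}
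The scheme $J_kZ$ is defined by $k+1$ equations, so its components have codimension at most $k+1$. Its open subset $J_kZ^\circ$ is smooth and irreducible of codimension $k+1$, with complement $B_k$. Therefore $J_kZ$ is an irreducible complete intersection which is smooth in codimension one, and it is normal by Serre's criterion.

By Lemma~\ref{lem:pullback}, a nonzero jet differential on $Y$ gives a nonzero regular function $Q$ on $J_kZ^\circ$, and $Q$ extends to $J_kZ$ by normality. It is invariant under the action of $\CC^*$ induced by the action on $Z$. This action has positive weights on all the coordinates of $\CC^{N(k+1)}$, so $Q$ is constant. A nonzero constant does not have positive weight.
\end{proof}

\begin{corollary}\label{cor:double}
Let $n\ge2$ and let $Y$ be a double cover of $\PP^n$ branched along a smooth hypersurface of even degree at least $2n+4$. Then $K_Y$ is ample and $k_0(Y)\ge2n-1$.
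\end{corollary}

\begin{proof}
The first assertion is the ramification formula. Take $P=w^2-G(x_0,\dots,x_n)$ and $k=2n-2$. If $x(0)=0$, then $G(x(t))\equiv0\bmod t^{k+1}$. So $B_k$ is the set where $x(0)=0$ and $\ord w\ge n$, which has codimension $2n+1=k+3$.
\end{proof}

\begin{lemma}\label{lem:brieskorn}
Let $P=x_1^{m_1}+\dots+x_N^{m_N}$ with all $m_\alpha\ge2$. Suppose that
\begin{equation}\label{eq:ceil}
\sum_{\alpha=1}^N\Big\lceil\frac l{m_\alpha}\Big\rceil\ \ge\ l+2\qquad\text{for }1\le l\le k+1 .
\end{equation}
Then $B_k$ has codimension at least $k+3$.
\end{lemma}

\begin{proof}
For a jet $(x_1(t),\dots,x_N(t))$ in $B_k$, let $l\ge1$ be the minimum of $k+1$ and of the numbers $m_\alpha\ord x_\alpha$. The jets with a given $l$ lie in the linear space defined by $\ord x_\alpha\ge\lceil l/m_\alpha\rceil$ for all $\alpha$. This space has codimension at least $l+2$, which settles the case $l=k+1$.

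If $l\le k$, there is an index $\beta$ such that $x_\beta=t^{l/m_\beta}u(t)$ with $u(0)\ne0$. The equation of the jet scheme becomes
\[
u(t)^{m_\beta}\equiv-t^{-l}\sum_{\alpha\ne\beta}x_\alpha(t)^{m_\alpha}\pmod{t^{k+1-l}} .
\]
Once the $x_\alpha$ with $\alpha\ne\beta$ are given, there are finitely many possibilities for the first $k+1-l$ coefficients of $u$. The codimension is therefore at least $(l+2)+(k+1-l)=k+3$.
\end{proof}

\subsection{The examples}
Write $n+2=2r+b$ with $r=\lfloor n/2\rfloor$ and $b\in\{2,3\}$. Put $\rho=s_r-1$. An immediate induction gives
\begin{equation}\label{eq:sylvester}
\rho=s_0\cdots s_{r-1}\ge2^{2^{r-1}},\qquad \frac1{s_0}+\dots+\frac1{s_{r-1}}+\frac1\rho=1 .
\end{equation}
Consider the polynomial
\begin{equation}\label{eq:example}
P=\sum_{j=0}^{r-1}\big(x_j^{2s_j}+y_j^{2s_j}\big)+z_1^{4\rho}+\dots+z_b^{4\rho}.
\end{equation}
It has degree $4\rho$ when $x_j$ and $y_j$ have weight $2\rho/s_j$ and the $z_i$ have weight $1$. The quotient $X=Z^\circ/\CC^*$ is a projective variety of dimension $n$.

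\begin{lemma}\label{lem:canonical}
The variety $X$ has canonical singularities and ample canonical class.
\end{lemma}

\begin{proof}
Near the image of a point $p\in Z^\circ$, the variety $X$ is the quotient of $T_pZ/T_p(\CC^*p)$ by the stabiliser of $p$. We use the Reid--Tai criterion \cite[Thm.~4.11]{Rei87}. Recall that the age of an automorphism with eigenvalues $e^{2\pi i\theta_j}$, $0\le\theta_j<1$, is $\sum\theta_j$. If every nontrivial element of a finite cyclic group has age at least $1$, then the group contains no reflections and the quotient is canonical.

Let $\zeta\ne1$ fix $p$. Then some $x_j$ or $y_j$ is nonzero at $p$, so $\zeta=e^{2\pi il/(2\rho)}$ with $0<l<2\rho$. Since $\zeta$ preserves $P$, it acts trivially on the normal line to $Z$ at $p$. It also acts trivially on $T_p(\CC^*p)$. Its age can thus be computed on $\CC^{n+2}$, where it equals
\[
2\sum_{j=0}^{r-1}\Big\{\frac l{s_j}\Big\}+\frac{bl}{2\rho},
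\]
braces denoting fractional parts. If $l\ge\rho$, the last term is at least $1$. If $l<\rho$, then $\sum_j\{l/s_j\}+l/\rho$ is a positive integer by \eqref{eq:sylvester}, so the age is at least $2(1-l/\rho)+l/\rho>1$.

Hence $X$ is canonical, and $\CC^*$ acts freely on $Z^\circ$ in codimension one. The sum of the weights is $4\rho-4+b$. By adjunction $K_X=\cO_X(4-b)$, which is ample.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Y$ be a resolution of $X$. It is of general type by Lemma~\ref{lem:canonical}. We check \eqref{eq:ceil} for $k=2\rho-3$. Let $1\le l\le2\rho-2$ and $l'=\lceil l/2\rceil$, so that $l'<\rho$. By \eqref{eq:sylvester},
\[
\sum_{j=0}^{r-1}\Big\lceil\frac l{2s_j}\Big\rceil=\sum_{j=0}^{r-1}\Big\lceil\frac{l'}{s_j}\Big\rceil\ \ge\ l'-\frac{l'}\rho\ >\ l'-1 .
\]
This integer is therefore at least $l'$. The left side of \eqref{eq:ceil} for the polynomial \eqref{eq:example} is then at least $2l'+b\ge l+2$. Lemma~\ref{lem:brieskorn} and Proposition~\ref{prop:hartogs} give $k_0(Y)\ge2\rho-2=2s_r-4$. Finally $2\rho-2\ge\rho\ge2^{2^{r-1}}$.
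\end{proof}

\section{The symbol along the flex lines}\label{sec:flex}

We return to a smooth hypersurface $X=\{P=0\}\subset\PP(V)$ of degree $d\ge n+3$, and take $k=n$. A line with contact of order $n+1$ at a point of $X$ defines an $n$-jet of $X$. We expand a jet differential around these straight jets and keep the first nonzero term. Its coefficients lead to sections of line bundles on the variety of such lines, and in small degree these line bundles have none.

\subsection{The variety of flex lines}
Let $F$ be the variety of flags $\CC x\subset S\subset V$ with $\dim S=2$. It has dimension $2n+1$. Put
\[
H=c_1\big((\CC x)^*\big),\qquad\psi=c_1\big((S/\CC x)^*\big).
\]
Consider a function of pairs of independent vectors $(x,y)$ which is invariant under $y\mapsto y+\gamma x$ and homogeneous of bidegree $(p,q)$. Such a function is a section of the line bundle of class $pH+q\psi$.

We have $c(V/S)=(1-H)^{-1}(1-\psi)^{-1}$, and $V/S$ has rank $n$. Hence $\sum_{i=0}^{n+1}H^i\psi^{n+1-i}=0$. Together with $H^{n+2}=0$, this gives
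\begin{equation}\label{eq:flag}
\psi^{n+2}=0,\qquad\int_FH^{n+1}\psi^n=1,\qquad\int_FH^n\psi^{n+1}=-1 .
\end{equation}
The class $\sigma:=c_{n-1}(V/S)=\sum_{i=0}^{n-1}H^i\psi^{n-1-i}$ satisfies
\begin{equation}\label{eq:sigma}
(\psi-H)\,\sigma=\psi^n-H^n .
\end{equation}
Since $V/S$ is globally generated, $\sigma$ has nonnegative degree on every effective cycle of dimension $n-1$ \cite[Ex.~12.1.7]{Ful98}. The same holds for $H^{n-1}$.

Let $\Delta\subset F$ be the scheme defined by $P(x+ty)\equiv0\bmod t^{n+1}$. It is the zero scheme of the section induced by $P$ of a quotient of $\Sym^dS^*$ of rank $n+1$. This quotient is generated by $\Sym^dV^*$ and has Chern roots $(d-j)H+j\psi$, $0\le j\le n$. So for general $P$ the scheme $\Delta$ is smooth of pure dimension $n$, with class
\[
[\Delta]=\prod_{j=0}^n\big((d-j)H+j\psi\big)=\sum_{i=0}^nc_i\,H^{n+1-i}\psi^i .
\]
The coefficients that we need are
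\[
c_0=\prod_{j=0}^n(d-j),\quad c_1=c_0\sum_{j=1}^n\frac j{d-j},\quad c_{n-1}=c_n\sum_{j=1}^n\frac{d-j}j,\quad c_n=d\,n! .
\]
From \eqref{eq:flag} and \eqref{eq:sigma} we obtain
\begin{align}
\int_\Delta H^n&=c_n>0,\label{eq:int1}\\
\int_\Delta(\psi-H)\,H^{n-1}&=c_{n-1}-2c_n>0,\label{eq:int2}\\
\int_\Delta(\psi-H)\,\sigma&=c_0-c_1-c_n=c_0\Big(1-\sum_{j=1}^n\frac j{d-j}-\binom{d-1}n^{-1}\Big).\label{eq:int3}
\end{align}
As $P$ varies, the total space of the family of schemes $\Delta$ is a vector bundle over $F$, hence irreducible. Monodromy therefore permutes the components of a general $\Delta$ transitively, and they all have the same class in $F$. The signs of \eqref{eq:int1}--\eqref{eq:int3} are thus unchanged when $\Delta$ is replaced by one of its components. We fix a component $\Delta_0$.

\subsection{The symbol}
\begin{proposition}\label{prop:flex}
Let $X$ be general. If $k_0(X)\le n$, then there are integers $q$ and $\nu\ge0$, with $q>0$ if $\nu=0$, such that the line bundle of class $q(\psi-H)-\nu H$ has a nonzero section on $\Delta_0$.
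\end{proposition}

\begin{proof}
Let $Q\ne0$ be a normalised jet differential of order $n$ and weight $m$ (Lemma~\ref{lem:normalised}). Let $W$ be the set of jets $f(t)=x+ty$ with $x,y$ independent and spanning a flag in $\Delta_0$. It is a principal bundle over $\Delta_0$ under the triangular subgroup of $\mathrm{GL}_2$. So $W$ is a smooth irreducible subvariety of $M_n$ of dimension $n+3$, that is, of codimension $(n-1)(n+2)$.

Near $W$, the $(n-1)(n+2)$ coordinates of $f_2,\dots,f_n$ cut out $W$ in $M_n$ as a scheme, because the remaining equations are those of the smooth scheme $\Delta$. They therefore form a basis of the conormal bundle of $W$. Let $\nu$ be the order of vanishing of $Q$ along $W$, which is finite since $M_n$ is irreducible. The \emph{symbol} of $Q$ is its class in the $\nu$-th symmetric power of the conormal bundle. It is a nonzero homogeneous polynomial of degree $\nu$ in the coordinates of $f_2,\dots,f_n$, whose coefficients are regular functions on $W$.

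Let $c(x,y)$ be a nonzero coefficient, and let $w$ be the weight of its monomial. By \eqref{eq:homog}, the substitution $f_j\mapsto\alpha\beta^jf_j$ multiplies $Q$ by $\beta^m$. Hence
\[
c(\alpha x,\alpha\beta y)=\alpha^{-\nu}\beta^{m-w}\,c(x,y),
\]
which says that $c$ has bidegree $(-\nu-q,\,q)$ with $q=m-w$.

The additive group acts on $W$ by $y\mapsto y+\gamma x$. Its generator is a locally nilpotent derivation of the ring of regular functions on $W$, and it changes the bidegree by $(1,-1)$. Applying it as many times as possible to $c$, we obtain a nonzero invariant function of bidegree $(-\nu-q,\,q)$ for some new integer $q$. This is a section of the line bundle of class $q(\psi-H)-\nu H$.

If $\nu=0$, then $c$ is the restriction of $Q$ to $W$. Since
\[
x+t(y+\gamma x)=(1+\gamma t)\Big(x+\frac t{1+\gamma t}\,y\Big)
\]
and $Q$ is normalised, \eqref{eq:homog} shows that $c$ is already invariant. In this case $q=m>0$.
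\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
We first check that
\begin{equation}\label{eq:condition}
\sum_{j=1}^n\frac j{d-j}+\binom{d-1}n^{-1}>1 .
\end{equation}
For $(n,d)=(2,5)$ the left side is $\frac14+\frac23+\frac16=\frac{13}{12}$. In general the Cauchy--Schwarz inequality gives
\[
\sum_{j=1}^n\frac j{d-j}\ \ge\ \frac{\big(\sum_jj\big)^2}{\sum_jj(d-j)}=\frac{n(n+1)/2}{d-(2n+1)/3},
\]
and this is at least $1$ when $d\le(n+2)(3n+1)/6$.

Suppose that $k_0(X)\le n$. Proposition~\ref{prop:flex} provides an effective divisor on $\Delta_0$, possibly zero, of class $q(\psi-H)-\nu H$. If $q>0$, its intersection with $\sigma$ is negative, by \eqref{eq:int3}, \eqref{eq:condition} and the inequality $\int_{\Delta_0}H\sigma\ge0$. If $q\le0$, then $\nu>0$, and its intersection with $H^{n-1}$ is negative by \eqref{eq:int1} and \eqref{eq:int2}. Both conclusions are impossible.
\end{proof}

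\section{Arbitrary smooth hypersurfaces}\label{sec:smooth}

On a special hypersurface the scheme $\Delta$ may be singular, and the previous argument does not apply. Instead we restrict the jet differential to a complete curve of jets and count zeros and poles. The zeros come from the terms of least degree, and the poles from the flex lines through one general point.

\begin{lemma}\label{lem:polar}
For general $y\in V$, the $n+1$ equations in $x$ given by $P(x+ty)\equiv0\bmod t^{n+1}$ define a finite subset of $\PP(V)$.
\end{lemma}

\begin{proof}
Consider the set of solutions $(x,y)$ with $x\ne0$. Take a component which dominates $V$ under the second projection, and a general point $(x,y)$ on it. Define
\[
\phi\colon V\longrightarrow\CC[t]/(t^{n+1}),\qquad\phi(u)=dP_{x+ty}(u).
\]
Every tangent vector $(u,u')$ to the component satisfies $\phi(u)+t\phi(u')=0$, and by generic smoothness every $u'\in V$ occurs. Hence the image of $\phi$ is an ideal. It contains a unit because $dP_x\ne0$, so $\phi$ is onto and its kernel is a line. The general fibre of the projection is therefore a cone of dimension one.
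\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Let $Q\ne0$ be a normalised jet differential of order $n$ and weight $m$. Choose a general $g(t)=g_1t+\dots+g_nt^n$ with $g_j\in V$. In $\PP(V\oplus\CC)$, with coordinates $[x:\lambda]$, let $\Gamma$ be the scheme defined by
\[
P(x)=0,\qquad\lambda^{-1}P_j(x+\lambda g)=0\quad(1\le j\le n).
\]
On the hyperplane $\lambda=0$ these equations become $P(x)=dP_x(g_1)=\dots=dP_x(g_n)=0$. The partial derivatives of $P$ have no common zero on $X$. So by Bertini's theorem this section of $\Gamma$ consists of $d(d-1)^n$ reduced points. Every component of $\Gamma$ has positive dimension and passes through one of these points. It follows that $\Gamma$ is a reduced complete intersection curve, smooth and transverse to the hyperplane at each of them.

The function $Q(x+\lambda g)$ is regular on $\Gamma$ outside the point $o=[0:1]$. It has finitely many zeros. Indeed, the zero locus of $Q$ in $M_n$ has dimension at most $(n+1)^2-1=\dim V^n$, so it meets the general fibre of $f\mapsto(f_1,\dots,f_n)$ in a finite set.

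\emph{Zeros.} Near a point where $\lambda=0$, the coefficients $\xi_1,\dots,\xi_n$ of the jet $[x+\lambda g(t)]$ in local coordinates on $X$ are $O(\lambda)$. By Lemma~\ref{lem:normalised} our function vanishes there to order at least $2m/(n+1)$.

\emph{Poles.} In the chart $\lambda=1$, the term of least degree in $x$ of $P_j(x+g)$ is the coefficient of $t^j$ in $P(x+tg_1)$, a form of degree $d-j$. By Lemma~\ref{lem:polar} these $n+1$ forms have no common zero on a general hyperplane of $\PP(V)$. The corresponding hyperplane through $o$ therefore meets $\Gamma$ at $o$ with multiplicity $\prod_{j=0}^n(d-j)$ \cite[Cor.~12.4]{Ful98}. By Lemma~\ref{lem:pole}, the sum of the pole orders over the branches of $\Gamma$ at $o$ is at most $m$ times this number.

On the normalisation of $\Gamma$ there are as many zeros as poles, so
\[
\frac{2m}{n+1}\,d(d-1)^n\ \le\ m\prod_{j=0}^n(d-j).
\]
This is the first inequality of the theorem. The second follows from
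\[
\prod_{j=2}^n\frac{d-j}{d-1}=\prod_{i=1}^{n-1}\Big(1-\frac i{d-1}\Big)<\exp\Big(-\frac{n(n-1)}{2(d-1)}\Big).
\]
If $d=n+3$ and $n\ge3$, the product is at most $12/(n+2)^2$, which is less than $2/(n+1)$.
\end{proof}

\section{Orders beyond the dimension}\label{sec:beyond}

For $k>n$ we compactify the space $M_k$. A jet differential has poles only on the boundary, and multiplication by it raises weights. Since weights are bounded above, the boundary cannot be too small. We then estimate the boundary by degenerating $X$ to a union of hyperplanes.

\subsection{The degree of the boundary}
Let $\overline M\subset\PP(V^{k+1})$ be the closure of the image of $M_k$. It has dimension $D=(k+1)(n+1)-1$. Let $Y\to\overline M$ be the normalised blow-up of the ideal generated by the coordinates of $f_0$, and let $\cO_Y(-E)$ be the inverse image of this ideal. In this section $H$ denotes the pull-back to $Y$ of the hyperplane class. Both $H$ and $h:=H-E$ are base point free, the latter being generated by the coordinates of $f_0$. The map $Y\to\overline M$ is an isomorphism where $f_0\ne0$.

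\begin{proposition}\label{prop:boundary}
If $k_0(X)\le k$, then $H^D\le kD\,(E\cdot H^{D-1})$.
\end{proposition}

\begin{proof}
The action $f_j\mapsto\beta^jf_j$ of $\CC^*$ lifts to $Y$ and to $\cO_Y(H)$. We claim that the weights of $H^0(Y,aH)$ lie in $[0,ka]$. This is clear for the elements of degree $a$ of the homogeneous coordinate ring of $\overline M$. A section $u$ of $aH$ of weight $w$ is integral over this ring. It thus satisfies a monic equation whose $i$-th coefficient has degree $ia$ and weight $iw$. If $w\notin[0,ka]$, all these coefficients vanish, and $u=0$.

Let $Q\ne0$ be a jet differential of order $k$ and weight $m$. By \eqref{eq:homog} it is a rational function on $Y$, and by Lemma~\ref{lem:pole} we have $\operatorname{div}Q+mE\ge0$. Fix integers $K,p\ge1$ and put
\[
R=H^0(Y,\,pmK\,H),\qquad R'=H^0(Y,\,pmK\,H-pm\,E)\subset R .
\]
Then $Q^pR'\subset R$. Define $U_0=R$ and $U_{i+1}=\{u\in U_i:\ Q^{pi}u\in R'\}$. By induction $Q^{pi}U_i\subset R$, and $U_i/U_{i+1}$ embeds in $R/R'$.

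Multiplication by $Q^{pi}$ raises weights by $pmi$, whereas the weights of $R$ lie in $[0,pmkK]$. Hence $U_{kK+1}=0$, and
\[
\dim R\le(kK+1)\,(\dim R-\dim R').
\]
The divisors $H$ and $KH-E=(K-1)H+h$ are nef. Letting $p\to\infty$, asymptotic Riemann--Roch gives
\[
H^D\le(kK+1)\Big(H^D-\big(H-\tfrac1KE\big)^D\Big).
\]
Now let $K\to\infty$.
\end{proof}

\subsection{Degeneration to hyperplanes}
Throw $k+1$ balls independently and uniformly into $d$ boxes. Let $\pi=\pi(n,d,k)$ be the probability that at least $n+1$ boxes are occupied.

\begin{lemma}\label{lem:count}
For general $X$ we have $h\cdot H^{D-1}\ge(1-\pi)\,d^{k+1}$.
\end{lemma}

\begin{proof}
Choose linear forms $\ell_1,\dots,\ell_d,\lambda$ on $V$, any $n+2$ of which are independent. Let $\Theta\cong\PP^{k+1}$ be the subspace of $\PP(V^{k+1})$ defined by $\lambda(f_0)=0$ and by $D-1$ general linear equations. Consider the system
\begin{equation}\label{eq:system}
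f\in\Theta,\qquad f_0\ne0,\qquad P_0(f)=\dots=P_k(f)=0 .
\end{equation}
If $P$ defines a smooth hypersurface, the number of isolated solutions, counted with multiplicity, is at most $h\cdot H^{D-1}$. This holds because $h$ and $H$ are base point free \cite[Thm.~12.2]{Ful98}.

Isolated solutions persist, with their total multiplicity, under small perturbations of $P$. Moreover $h\cdot H^{D-1}$ is constant for $P$ in a nonempty Zariski open set. It is therefore enough to find $(1-\pi)d^{k+1}$ isolated solutions of \eqref{eq:system}, with multiplicity, for $P=\ell_1\cdots\ell_d$.

For this $P$, the zero set of $P_0,\dots,P_k$ is the union of the linear spaces
\[
L_v=\{f:\ \ord\ell_i(f(t))\ge v_i\text{ for all }i\},\qquad v_i\ge0,\quad v_1+\dots+v_d=k+1 .
\]
Suppose that $v$ has at most $n$ nonzero entries. The forms $\ell_i$ with $v_i>0$, the form $\lambda$, and any one further $\ell_i$ are then independent. Hence $L_v$ has codimension $k+1$ and meets $\Theta$ in a single point $f^v$. At this point $f_0\ne0$, and $\ord\ell_i(f^v(t))=v_i$ whenever $v_i\le k$. In particular $f^v$ lies on no other $L_{v'}$, so it is an isolated solution.

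To bound its multiplicity, replace the condition that $t^{k+1}$ divide $P(f(t))$ by the condition that $\prod_{j=0}^k(t-j\varepsilon)$ divide it. This deforms the $k+1$ equations $P_j=0$. Let $\varphi\colon\{0,\dots,k\}\to\{1,\dots,d\}$ be a map with fibres of sizes $v_1,\dots,v_d$. The conditions
\[
\prod_{\varphi(j)=i}(t-j\varepsilon)\ \text{ divides }\ \ell_i(f(t))\qquad(1\le i\le d)
\]
are $k+1$ linear equations, which tend to those of $L_v$ as $\varepsilon\to0$. They define a solution of the deformed system in $\Theta$, which tends to $f^v$.

For small $\varepsilon\ne0$, distinct maps $\varphi$ give distinct solutions. Indeed, if some $v_i$ equals $k+1$, there is only one $\varphi$. Otherwise $\ell_i(f(t))$ has exactly $v_i$ zeros near the origin, and these zeros determine $\varphi^{-1}(i)$. So the multiplicity of $f^v$ is at least the number of such maps $\varphi$. Summing over $v$, we count all the maps whose image has at most $n$ elements, and there are $(1-\pi)d^{k+1}$ of them.
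\end{proof}

\begin{corollary}\label{cor:boxes}
If $\pi(n,d,k)<\dfrac1{k(k+1)(n+1)}$, then a general hypersurface of degree $d$ in $\PP^{n+1}$ has $k_0>k$.
\end{corollary}

\begin{proof}
By B\'ezout's theorem $H^D\le d^{k+1}$. Lemma~\ref{lem:count} then gives
\[
E\cdot H^{D-1}=H^D-h\cdot H^{D-1}\le\pi\,H^D .
\]
Since $H^D>0$ and $kD\pi<1$, the inequality of Proposition~\ref{prop:boundary} fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:boxes}]
Let $T$ be the number of throws needed to occupy $n+1$ boxes, so that $\pi=\Pr(T\le k+1)$. It is a sum of independent geometric random variables with success probabilities $1-i/d$, $0\le i\le n$. For an integer $s\ge1$, Markov's inequality applied to $(1+s/d)^{-T}$ gives
\[
\pi\le\Big(1+\frac sd\Big)^{k+1}\prod_{i=0}^n\frac{d-i}{d-i+s}=\Big(1+\frac sd\Big)^{k+1}\prod_{j=1}^s\frac{d-n-1+j}{d+j}.
\]
Each factor of the last product is at most $(d-n+s)/d$. With $\Lambda=\log\frac d{d-n}$, we obtain
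\begin{equation}\label{eq:tail}
\log\pi\le s\Big(\frac{k+1}d-\Lambda+\log\Big(1+\frac s{d-n}\Big)\Big).
\end{equation}
Take $k=\lfloor(1-\eta)d\Lambda\rfloor$ and $s=\lceil\log^2n\rceil$. Since $d\le Cn$, we have $\Lambda\ge\Lambda_0:=\log\frac C{C-1}>0$.

The last logarithm in \eqref{eq:tail} is $o(\Lambda)$, uniformly in $d$. Indeed, if $d-n\ge\sqrt n$, it tends to zero. If $d-n<\sqrt n$, it is $O(\log\log n)$, while $\Lambda\ge\frac12\log n$. So for large $n$
\[
\log\pi\le-\tfrac12\,\eta\,\Lambda_0\log^2n .
\]
On the other hand $k=O(n\log n)$, so $\log\big(k(k+1)(n+1)\big)=O(\log n)$. Corollary~\ref{cor:boxes} applies and gives $k_0(X)\ge k+1>(1-\eta)d\Lambda$.
\end{proof}

\section{Final remarks}\label{sec:remarks}

We end with the sharpness of the quadratic bounds, the relation with the classical range $k<n$, and the limits of what has been proved.

\begin{remark}[Fermat hypersurfaces]\label{rem:fermat}
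We recall the classical Wronskian construction (see \cite[\S11]{Dem97}). On the Fermat hypersurface $x_0^d+\dots+x_{n+1}^d=0$, the Wronskian of $x_0^d,\dots,x_n^d$ is a nonzero jet differential of order $n$ with values in $\cO((n+1)d)$. Up to sign it does not depend on which of the $n+2$ variables is omitted. It is therefore divisible by $(x_0\cdots x_{n+1})^{d-n}$, and the quotient has values in $\cO(n(n+2)-d)$. Thus $k_0\le n$ for $d\ge n(n+2)$.

So the exponent $2$ in Theorem~\ref{thm:smooth} is optimal. Moreover, no argument valid for all smooth hypersurfaces can improve the range of Theorem~\ref{thm:flex} by more than a factor $2+o(1)$.
\end{remark}

\begin{remark}[The classical range]
Let $X\subset\PP^{n+1}$ be smooth of degree $d>k$. In the notation of \S\ref{sec:double}, $B_k$ is the linear space $\{f_0=0\}$, of codimension $n+2$. Proposition~\ref{prop:hartogs} then applies exactly when $k<n$, and it recovers the vanishing theorem of \cite{Div08} for these hypersurfaces. Theorem~\ref{thm:main} comes from the fact that weighted cones can satisfy the same criterion for much longer.
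\end{remark}

\begin{remark}[What remains open]
Our theorems are lower bounds, and apart from Remark~\ref{rem:fermat} we do not claim that they are sharp. For general hypersurfaces, the degree from which order $n$ is available lies between about $n^2/2$ and $27n^4$; for surfaces in $\PP^3$ it lies between $6$ and $15$. The true size of $k_0$ in degree $n+3$ may well be much larger than $n\log n$. Finally, the varieties of Theorem~\ref{thm:main} have singular canonical models. We do not know how fast $k_0$ can grow among smooth $n$-folds with ample canonical bundle.
\end{remark}

\end{document}
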